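\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{exam}[theo]{Example}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Frac}{Frac}
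\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[The weak Gelfand-Kirillov conjecture]{Enveloping skew fields and the weak Gelfand-Kirillov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we disprove the conjecture of Alev, Ooms and Van den Bergh that the enveloping skew field of an algebraic Lie algebra becomes a Weyl skew field after a finite extension of its centre. We first construct an algebraic Lie algebra of dimension $44$ for which no extension of the centre has this effect, even stably. We then show that, over the algebraic closure of its centre, the enveloping skew field of every algebraic Lie algebra is the skew field of differential operators on a variety stably birational to the generic coadjoint orbit. As a consequence, the conjecture holds whenever the generic coadjoint stabilizer is connected. Both proofs split off a Heisenberg algebra by a Sugawara-type construction.
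\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The enveloping algebra of a finite-dimensional complex Lie algebra $\q$ has a skew field of fractions $D(\q)$. The simplest skew fields of this kind are the Weyl skew fields $D_n(K)=\Frac A_n(K)$, where $A_n(K)$ is the $n$-th Weyl algebra over a field $K$. In 1966, Gelfand and Kirillov \cite{GK1} conjectured that $D(\q)$ is a Weyl skew field over a purely transcendental extension of $\C$ whenever $\q$ is the Lie algebra of a linear algebraic group. This is true for $\mathfrak{sl}_n$ and $\mathfrak{gl}_n$ \cite{GK1}, for solvable algebraic Lie algebras \cite{BGR,J,Mc}, for various semi-direct products \cite{N,O}, and in dimension at most eight \cite{AOV2}. Counterexamples were found by Alev, Ooms and Van den Bergh \cite{AOV1} among semi-direct products, and by Premet \cite{P} among simple Lie algebras.

In these counterexamples the obstruction disappears when the centre is enlarged. For semisimple Lie algebras this was already known to Gelfand and Kirillov \cite{GK2}. Alev, Ooms and Van den Bergh conjectured that the same is true in general (see \cite{AOV1} and \cite[Section 1.2]{P}).

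\medskip
\noindent{\bf Weak Gelfand-Kirillov conjecture.}
{\it Let $\q$ be an algebraic Lie algebra and let $Z$ be the centre of $D(\q)$. Then $D(\q)\otimes_ZZ'$ is a Weyl skew field for some finite field extension $Z'$ of $Z$.}
\medskip

One may ask in addition that $Z'$ be purely transcendental over $\C$. We do not impose this, so a counterexample refutes both versions. To our knowledge, both have remained open.

In this paper, we settle the conjecture by means of the splitting on which Liu, Pei, Xia and Zhao \cite{LPXZ} base their classification of simple smooth modules over the superconformal current algebra. At nonzero level, they subtract from each Virasoro generator $L$ a quadratic expression $\bar L$ in the Heisenberg-Clifford generators. The difference $L'=L-\bar L$ commutes with those generators, and a semi-direct product turns into a tensor product. The construction of $\bar L$ is taken there from \cite{KT}, and its finite-dimensional form is classical \cite{Di,N}. We apply it inside $D(\q)$, where the level is an invertible function rather than a scalar. What remains after the splitting is a ring of differential operators on a variety, and this variety need not be stably rational. Our results are the following.

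\medskip
\noindent{\bf Main theorem 1} (Theorem \ref{main1})
{\it Let $\g$ be the $44$-dimensional algebraic Lie algebra of Definition \ref{def-g}. The centre $Z$ of $D(\g)$ is a field of rational functions in four variables. For no field extension $K$ of $Z$ is $\Frac(D(\g)\otimes_ZK)$ a Weyl skew field, and this remains so after adjoining finitely many pairs of Weyl generators. In particular, the weak Gelfand-Kirillov conjecture is false.}
\medskip

The obstruction in {\bf Main theorem 1} is an unramified Brauer class of the kind found by Saltman \cite{S} and Bogomolov \cite{Bo} for quotients by finite groups. It is carried over to skew fields by reduction modulo $p$, following Premet \cite{P} and Tikaradze \cite{T}. The new point is that such a class can occur on the generic coadjoint orbit of a connected group. The next theorem describes what is true for an arbitrary algebraic Lie algebra.

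\medskip
\noindent{\bf Main theorem 2} (Theorem \ref{main2})
{\it Let $Q$ be a connected complex linear algebraic group with Lie algebra $\q$, and let $K$ be an algebraic closure of the centre $Z$ of $D(\q)$. There are $m\ge0$ and a closed subgroup $S\subset Q_K$, with solvable identity component $S^0$, such that

{\rm(i)} $D(\q)\otimes_ZK$ is the skew field of differential operators on $\A^m\times Q_K/S$;

{\rm(ii)} $Q_K/S$ is stably birational to the generic coadjoint orbit;

{\rm(iii)} $S/S^0$ is a quotient of the component group of the generic coadjoint stabilizer.}

\medskip
\noindent{\bf Main theorem 3} (Theorem \ref{main3})
{\it If the generic coadjoint stabilizer of $Q$ is connected, then the weak Gelfand-Kirillov conjecture holds for $\q$.}
\medskip

The hypothesis of {\bf Main theorem 3} is satisfied by semisimple groups and by the groups of \cite{AOV1}. This explains why the earlier counterexamples do not survive an extension of the centre.

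Section 2 collects the tools that we need. In Section 3, we construct the counterexample. Section 4, which is independent of Section 3, treats arbitrary algebraic Lie algebras. Its induction follows the pattern of the algebraic Mackey theory of \cite{Di,Du,N}. In Section 5, we deduce {\bf Main theorem 3} and give further examples.

Throughout, $Z(D)$ is the centre of a ring $D$, and $X_K$ is obtained from $X$ by extending scalars to $K$. For an algebraic group $H$, we write $H^0$ for its identity component and $H_u$ for its unipotent radical. If a Lie algebra $\q$ acts by derivations on a commutative algebra $F$, then $F\#U(\q)$ is the smash product.

\section{Notations and preliminaries}

In this section, we fix notation and prove two general lemmas on skew fields.

\subsection{Skew fields of differential operators}

Let $X$ be a geometrically integral variety over a field $K$ of characteristic zero, and let $X_0\subset X$ be a smooth dense affine open subset. The ring $\cD(X_0)$ of differential operators is a simple Noetherian domain with centre $K$ \cite[Chapter 15]{MR}. Hence
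$$D(X):=\Frac\cD(X_0)$$
has centre $K$. It depends only on the extension $K(X)/K$, and $D(\A^n_K)=D_n(K)$.

For a skew field $D$ of characteristic zero with centre $Z$, set
$$D\langle m\rangle=\Frac\big(D\otimes_ZA_m(Z)\big),\qquad \overline D=D\otimes_Z\overline Z,$$
where $\overline Z$ is an algebraic closure of $Z$. Thus $D(X)\langle m\rangle=D(\A^m\times X)$.

\begin{defi}
An extension of skew fields $D\subset D'$ is called {\bf scalar} if $D'$ is generated, as a skew field, by $D$ and a subfield $L\subset Z(D')$ which is algebraic over $L\cap D$.
\end{defi}

\begin{lemm}\label{scalar}
Let $D\subset D'$ be scalar. Then $Z(D')$ is an algebraic extension of $Z(D)$ and $D'=D\otimes_{Z(D)}Z(D')$. In particular $\overline{D'}\cong\overline D$. The extension $D\langle m\rangle\subset D'\langle m\rangle$ is also scalar.
\end{lemm}

\begin{proof}
The field $Z=Z(D)$ commutes with $D$ and $L$, so it is central in $D'$. It contains $L\cap D$, so $Z'=ZL$ is algebraic over $Z$. The ring $D\otimes_ZZ'$ is simple with centre $Z'$, and therefore embeds in $D'$. It is then a domain and a union of subrings of finite dimension over $D$. Hence it is a skew field, and it equals $D'$. The last assertion is immediate from the definition.
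\end{proof}

\subsection{Reduction modulo $p$}

The next lemma is a variant of results in \cite{P,T}. We include a proof.

\begin{lemm}\label{modp}
Let $X$ be a smooth affine scheme over $\Lambda=\Z[1/N]$ with geometrically integral fibres of dimension $d$. Suppose that $D(X_K)$ is a Weyl skew field for some algebraically closed field $K$ of characteristic zero. Then $\A^d\times X_\kappa$ is rational for some algebraically closed field $\kappa$ of prime characteristic $p\nmid N$.
\end{lemm}

\begin{proof}
After shrinking $X$ and replacing $N$ by a multiple, we may assume that $X$ has \'etale coordinates, with partial derivatives $\partial_1,\dots,\partial_d$. By generic freeness we may also assume that $\cO(X)$ is a free $\Lambda$-module. Then
$$\cD_\Lambda=\bigoplus\cO(X)\,\partial_1^{a_1}\cdots\partial_d^{a_d}$$
is a finitely generated $\Lambda$-algebra and a free $\Lambda$-module. Fix a basis of it. For every field $\kappa$ over $\Lambda$, the ring $\cD_\kappa=\cD_\Lambda\otimes\kappa$ is a Noetherian domain. If $\kappa$ is algebraically closed of characteristic $p$, then $\cD_\kappa$ is an Azumaya algebra of degree $p^d$ over its centre, which is the polynomial ring $\cO(X_\kappa)^p[\partial_1^p,\dots,\partial_d^p]$ \cite{BMR}. In particular, $A_n(\kappa)$ is Azumaya of degree $p^n$ over a polynomial ring $C$ in $2n$ variables.

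Put $E=D(X_K)=\Frac\cD_K$. Let $v$ be a valuation of $K$ whose ring contains $\Lambda$. Its residue field $\kappa$ is algebraically closed. For $a\in\cD_K$, let $v(a)$ be the least value of a coordinate of $a$ in the fixed basis. Since $\cD_\kappa$ is a domain, $v(ab)=v(a)+v(b)$. Hence $v$ extends to a valuation of $E$ by $v(ab^{-1})=v(a)-v(b)$. Every fraction can be written with $v(b)=0$, so the residue skew field is $E_\kappa=\Frac\cD_\kappa$.

{\bf Claim.} Given finitely many nonzero elements of $E$, one can choose $v$ with $\operatorname{char}\kappa>0$ so that all of them have value $0$.

Write these elements as fractions. Let $\Lambda'\subset K$ be the ring generated by $\Lambda$, the nonzero coordinates of the numerators and denominators, and the inverses of these coordinates. It is finitely generated, so its quotient by a maximal ideal $\mathfrak m$ is a finite field. Any valuation ring of $K$ dominating $\Lambda'_{\mathfrak m}$ proves the claim.

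By assumption, $E$ is the skew field of fractions of a Weyl algebra over its centre $K$, with standard generators $w=(w_1,\dots,w_{2n})$. Write each member $a$ of a finite generating set of $\cD_\Lambda$ as $P_a(w)R_a(w)^{-1}$ with $P_a,R_a\in A_n(K)$. Apply the claim to the $w_j$, the $R_a(w)$, and the nonzero coefficients of the $P_a$ and $R_a$. The residues of the $w_j$ define a homomorphism $\theta:A_n(\kappa)\to E_\kappa$, and its image generates $E_\kappa$ as a skew field.

The field $L=\Frac\theta(C)$ is therefore central in $E_\kappa$. The central simple $L$-algebra $A_n(\kappa)\otimes_CL$ embeds in $E_\kappa$, so it is a skew field and equals $E_\kappa$. Comparing degrees and centres gives $n=d$ and
$$L=\kappa(X)^p(\partial_1^p,\dots,\partial_d^p).$$
This field has transcendence degree $2d$ and is generated over $\kappa$ by $2d$ elements, so it is purely transcendental. Since $X_\kappa$ is defined over $\F_p$, it is $\kappa$-isomorphic to $\kappa(\A^d\times X)$.
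\end{proof}

\subsection{Quaternion classes}\label{brauer}

Let $\kappa$ be algebraically closed of characteristic different from $2$, and let $F$ be a finitely generated extension of $\kappa$. The quaternion class $(a,b)\in\Br F$ is bimultiplicative in $a,b\in F^*/F^{*2}$, and $(a,a)=(a,-1)=0$. A class of order at most $2$ is {\it unramified} if its residue vanishes at every discrete valuation $v$ of $F$ which is trivial on $\kappa$. We use three standard facts.

\begin{itemize}
\item[(B1)] The residue of $(a,b)$ at $v$ is the square class of the reduction of $a^{v(b)}b^{-v(a)}$. It vanishes if $v(a)$ and $v(b)$ are even \cite{GS}.
\item[(B2)] If $F'$ is the function field of the conic $X_1^2+aX_2^2=b$ over $F$, then the kernel of $\Br F\to\Br F'$ is generated by $(a,b)$. If $F'/F$ is purely transcendental, the kernel is zero \cite{GS}.
\item[(B3)] If $F$ is stably rational over $\kappa$, then every unramified class is zero \cite{S,CO}.
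\end{itemize}

\section{The enveloping skew field of a $44$-dimensional Lie algebra}

In this section, we construct the counterexample.

\subsection{The Lie algebra}

Let $\ft$ be the Lie algebra of $\Gm^4$, and let $\varepsilon_1,\dots,\varepsilon_4\in\ft^*$ be the standard characters. Set
\begin{equation}\label{weights}
\begin{aligned}
(\alpha_1,\beta_1)&=(\varepsilon_1,\ \varepsilon_2),&\qquad
(\alpha_3,\beta_3)&=(\varepsilon_1+\varepsilon_3,\ \varepsilon_2+\varepsilon_4),\\
(\alpha_2,\beta_2)&=(\varepsilon_3,\ \varepsilon_4),&
(\alpha_4,\beta_4)&=(\varepsilon_1+\varepsilon_4,\ \varepsilon_2+\varepsilon_3+\varepsilon_4).
\end{aligned}
\end{equation}

\begin{defi}\label{def-g}
The Lie algebra $\g$ is the direct sum of $\ft$ and the vector space with basis
$$\{J_{i,a},\ u_{i,a},\ v_{i,a},\ x_i\mid 1\le i\le4,\ 1\le a\le3\},$$
with the following brackets, where $h\in\ft$ and $\epsilon_{abc}$ is the alternating symbol:
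\begin{gather*}
[J_{i,a},X_{i,b}]=\sum_c\epsilon_{abc}X_{i,c}\quad(X=J,u,v),\qquad [x_i,v_{i,a}]=u_{i,a},\\
[h,u_{i,a}]=\alpha_i(h)u_{i,a},\qquad [h,v_{i,a}]=\beta_i(h)v_{i,a},\qquad [h,x_i]=(\alpha_i-\beta_i)(h)x_i.
\end{gather*}
The brackets not determined by these and skew-symmetry are zero.
\end{defi}

Let $V$ be the span of the $u_{i,a}$ and $v_{i,a}$, and let
$$G_0=SO_3^4\times(\Gm^4\ltimes\mathbb G_a^4),$$
where $\Gm^4$ acts on the $i$-th copy of $\mathbb G_a$ by $\alpha_i-\beta_i$. The group $G_0$ acts linearly on $V$: the $i$-th copy of $SO_3$ rotates the triples $u_i=(u_{i,1},u_{i,2},u_{i,3})$ and $v_i=(v_{i,1},v_{i,2},v_{i,3})$, the torus scales them by $\alpha_i$ and $\beta_i$, and the $i$-th copy of $\mathbb G_a$ adds multiples of $u_i$ to $v_i$. Then $\g$ is the Lie algebra of $G=G_0\ltimes V$. So $\g$ is algebraic, of dimension $20+24=44$.

\subsection{Splitting off the Heisenberg algebra}

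Write $\cdot$ for the standard scalar product of triples. The elements
$$\ell_i=u_i\cdot u_i,\qquad \Delta_i=\ell_i\,(v_i\cdot v_i)-(u_i\cdot v_i)^2$$
of $U(\g)$ commute with all $J_{j,a},u_{j,a},v_{j,a},x_j$, and have $\ft$-weights $2\alpha_i$ and $2\alpha_i+2\beta_i$. So they are normal elements, and we let $U'$ be the ring obtained from $U(\g)$ by inverting them.

We have $[x_i,u_i\cdot v_i]=\ell_i$, which is a Heisenberg relation of level $\ell_i$. Define
\begin{equation}\label{primes}
\begin{gathered}
y_i=\ell_i^{-1}(u_i\cdot v_i),\qquad w_i=v_i-y_iu_i,\\
\bar h=\sum_i(\beta_i-\alpha_i)(h)\,y_ix_i,\qquad h'=h-\bar h\quad(h\in\ft).
\end{gathered}
\end{equation}
Then $u_i\cdot w_i=0$, and $m_i:=w_i\cdot w_i=\Delta_i/\ell_i$ has weight $2\beta_i$. By \eqref{weights}, the elements
\begin{equation}\label{centre}
c_1=\frac{\ell_3}{\ell_1\ell_2},\qquad c_2=\frac{m_3}{m_1m_2},\qquad
c_3=\frac{\ell_4}{\ell_1m_2},\qquad c_4=\frac{m_4}{m_1\ell_2m_2}
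\end{equation}
are central in $U'$. Consider the affine variety
$$M=\{(u_i,w_i)_{1\le i\le4}\in(\A^3\times\A^3)^4\mid u_i\cdot w_i=0,\ \ell_im_i\neq0\}$$
and the morphism $c=(c_1,\dots,c_4):M\to\Gm^4$.

\begin{prop}\label{split-g}
The morphism $c$ is smooth with geometrically integral fibres, and
$$U'\cong A_4(\C)\otimes\cD(M/\Gm^4)$$
as $\C[c_1^{\pm1},\dots,c_4^{\pm1}]$-algebras, where the second factor is the ring of differential operators along the fibres of $c$.
\end{prop}

\begin{proof}
We have $[x_i,y_j]=\delta_{ij}$, so the $x_i,y_i$ generate a copy of $A_4(\C)$. They commute with all $J_{j,a}$, $u_{j,a}$ and $w_{j,a}$. Moreover,
$$[h,x_i]=(\alpha_i-\beta_i)(h)x_i=[\bar h,x_i],\qquad [h,y_i]=(\beta_i-\alpha_i)(h)y_i=[\bar h,y_i],$$
so they commute with every $h'$. The $h'$ commute with each other and with the $J_{i,a}$, and
$$[h',u_i]=\alpha_i(h)u_i,\qquad [h',w_i]=\beta_i(h)w_i.$$
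Thus the $J_{i,a}$ and the $h'$ span a Lie algebra $\mathfrak l\cong\mathfrak{so}_3^4\oplus\ft$, which acts on $\cO(M)$ through the natural action of $SO_3^4\times\Gm^4$.

The substitution $v_i=w_i+y_iu_i$ identifies $U(V)[\ell_i^{-1},\Delta_i^{-1}]$ with $\C[y_1,\dots,y_4]\otimes\cO(M)$. By the PBW Theorem, $U'$ is free over this ring on the ordered monomials in the $x_i$, the $J_{i,a}$ and a basis of $\ft$. Replacing each $h$ by $h'$ is unitriangular with respect to the degree in $\ft$. Hence
$$U'\cong A_4(\C)\otimes\big(\cO(M)\#U(\mathfrak l)\big).$$

The group $SO_3$ acts simply transitively on orthogonal pairs of vectors with prescribed nonzero squared lengths. So $(\ell_i,m_i)_i:M\to\Gm^8$ is an $SO_3^4$-torsor. On $\Gm^8$ take as coordinates $c_1,\dots,c_4$ and
\begin{equation}\label{z}
z_1=\ell_1,\qquad z_2=m_1,\qquad z_3=\ell_2,\qquad z_4=m_2.
\end{equation}
This shows that $c$ is smooth with geometrically integral fibres. In these coordinates $\ft$ acts by the vector fields $2z_s\,\partial/\partial z_s$. Therefore a basis of $\mathfrak l$ is an $\cO(M)$-basis of the vector fields along the fibres of $c$, and $\cO(M)\#U(\mathfrak l)=\cD(M/\Gm^4)$.
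\end{proof}

\subsection{The remaining variety}

Let $Y$ be the fibre of $c$ over $(1,1,1,1)$. For $\gamma=\sum n_s\varepsilon_s$ write $z^\gamma=\prod z_s^{n_s}$. By \eqref{centre} and \eqref{z}, the variety $Y\subset\Gm^4\times\A^{24}$ is given by the equations
\begin{equation}\label{Y}
u_i\cdot u_i=z^{\alpha_i},\qquad u_i\cdot w_i=0,\qquad w_i\cdot w_i=z^{\beta_i}\qquad(1\le i\le4).
\end{equation}
These equations define an $SO_3^4$-torsor over $\Gm^4$ already over $\Z[1/2]$. So we regard $Y$ as a smooth affine $\Z[1/2]$-scheme with geometrically integral fibres.

\begin{prop}\label{irrational}
If $\kappa$ is an algebraically closed field of characteristic different from $2$, then $Y_\kappa$ is not stably rational.
\end{prop}

\begin{proof}
Let $F=\kappa(z_1,\dots,z_4)$ and $W=\bigoplus_s\F_2\varepsilon_s$. The map
$$\textstyle\bigwedge^2W\to\Br F,\qquad \gamma\wedge\gamma'\mapsto(z^\gamma,z^{\gamma'})$$
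is injective, as one sees by taking residues along the divisors $z_s=0$. Let $\phi:\bigwedge^2W\to\Br\kappa(Y)$ be its composite with restriction.

{\bf Claim 1.} The kernel of $\phi$ is spanned by the four elements $\alpha_i\wedge\beta_i$.

Consider the equations $u\cdot u=a$, $u\cdot w=0$, $w\cdot w=b$ over an extension of $\kappa$, with $ab\ne0$. Since $-1$ is a square, the first equation can be written as $u_+u_-+u_3^2=a$, which is a rational surface. The forms $\langle1,1\rangle$ and $\langle a,a\rangle$ are both hyperbolic, so $\langle1,1,1\rangle\cong\langle a\rangle\perp\langle1,a\rangle$. By Witt cancellation, $u^\perp\cong\langle1,a\rangle$ over the function field of this surface. Thus $w$ runs over the conic $X_1^2+aX_2^2=b$.

By \eqref{Y}, the field $\kappa(Y)$ is obtained from $F$ by four such steps, with $a=z^{\alpha_i}$ and $b=z^{\beta_i}$. Applying (B2) at each step proves Claim 1.

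Write $\F_4=\F_2(\omega)$, and identify $W$ with $\F_4^2$ by
$$\varepsilon_1=(1,0),\qquad\varepsilon_2=(\omega,0),\qquad\varepsilon_3=(0,1),\qquad\varepsilon_4=(0,\omega).$$
The determinant over $\F_4$ is a surjective $\F_2$-linear map $\det:\bigwedge^2W\to\F_4$, the exterior square being taken over $\F_2$. Its kernel has dimension $6-2=4$.

{\bf Claim 2.} $\ker\phi=\ker\det$.

By \eqref{weights}, $\beta_i=\omega\alpha_i$ in $W$ for each $i$, so $\alpha_i\wedge\beta_i\in\ker\det$. With $e_{st}=\varepsilon_s\wedge\varepsilon_t$, these four elements are
$$e_{12},\qquad e_{34},\qquad e_{12}+e_{14}+e_{23}+e_{34},\qquad e_{12}+e_{13}+e_{14}+e_{24}+e_{34}.$$
They are linearly independent, so Claim 2 follows from Claim 1.

Since $\det(e_{13})=1$, the class $\eta=\phi(e_{13})=(z_1,z_3)$ is nonzero in $\Br\kappa(Y)$.

{\bf Claim 3.} The class $\eta$ is unramified.

Let $v$ be a discrete valuation of $\kappa(Y)$, trivial on $\kappa$. The kernel of the linear form $\gamma\mapsto v(z^\gamma)\bmod2$ contains an $\F_2$-subspace $W_0\subset W$ of dimension $3$. Choose $0\ne\gamma\in W_0\cap\omega^{-1}W_0$. Then $\F_4\gamma\subset W_0$. Choose $\gamma'\in W_0\setminus\F_4\gamma$. Then $\det(\gamma\wedge\gamma')\ne0$, and after multiplying $\gamma$ by an element of $\F_4^*$ we have $\det(\gamma\wedge\gamma')=1$. By Claim 2, $\eta=(z^\gamma,z^{\gamma'})$. Both entries have even valuation, so the residue of $\eta$ at $v$ vanishes by (B1).

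The proposition now follows from (B3).
\end{proof}

We can now prove the first main result.

\begin{theo}\label{main1}
The centre of $D(\g)$ is the purely transcendental field $Z=\C(c_1,c_2,c_3,c_4)$. For every field $K\supset Z$, the ring $D(\g)\otimes_ZK$ is an Ore domain. If $E$ is its skew field of fractions and $r\ge0$, then $E\langle r\rangle$ is not isomorphic to a Weyl skew field.
\end{theo}

\begin{proof}
Let $Z=\C(c_1,\dots,c_4)$ and let $X$ be the generic fibre of $c$, a variety over $Z$. By Proposition \ref{split-g}, $D(\g)=D(\A^4\times X)$, so its centre is $Z$. Taking common denominators shows that
$$\cD(\A^4\times X_K)\subset D(\g)\otimes_ZK\subset D(\A^4\times X_K).$$
Hence the middle ring is an Ore domain, and $E\langle r\rangle=D(\A^{4+r}\times X_K)$.

Suppose that this is a Weyl skew field. Then it is generated over its centre $K$ by a system of Weyl generators. The same elements generate $D(\A^{4+r}\times X_{\overline K})$ over $\overline K$, so we may assume that $K$ is algebraically closed. Dividing $u_3,w_3,u_4,w_4$ by square roots of $c_1,c_2,c_3,c_4$, respectively, gives $X_K\cong Y_K$. Now apply Lemma \ref{modp} to $\A^{4+r}\times Y$ with $N=2$. It shows that $Y_\kappa$ is stably rational for some algebraically closed field $\kappa$ of odd characteristic. This contradicts Proposition \ref{irrational}.
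\end{proof}

\section{Enveloping skew fields of arbitrary algebraic Lie algebras}

In this section, we describe $\overline{D(\q)}$ for every algebraic Lie algebra $\q$. The ground field grows during the argument. So we let $Q$ be a connected linear algebraic group, with Lie algebra $\q$, over any algebraically closed field $k$ of characteristic zero.

By Rosenlicht's theorem \cite{R1}, an irreducible variety $M$ with an action of an algebraic group $H$ has a stable dense open subset with a geometric quotient, whose function field is $k(M)^H$. We call the geometric generic fibre of the quotient map the {\it generic orbit} of $M$. It is a homogeneous space over the algebraic closure of $k(M)^H$, and the stabilizer of one of its points is the {\it generic stabilizer}.

We also use that, over any field of characteristic zero, a torsor under a unipotent group has a rational point and is an affine space.

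\subsection{Triples and their skew fields}

\begin{defi}
A {\bf triple} $\tau=(H,\n,\chi)$ consists of a closed subgroup $H\subset Q$, an $H$-stable subspace $\n$ of $\fu=\operatorname{Lie}H_u$, and an $H$-invariant form $\chi\in\n^*$. It is of {\bf Heisenberg type} if $[\fu,\fu]\subset\n$ and the form $\chi([\cdot,\cdot])$ on $\fu/\n$ is nondegenerate. The case $\fu=\n$ is allowed.
\end{defi}

Let $\h=\operatorname{Lie}H$, $F=k(Q/H)$ and $\cA=F\otimes\q$. Through infinitesimal left translations, $\cA$ is the space of rational vector fields on $Q$ which are invariant under right translation by $H$. It is a Lie-Rinehart algebra over $F$, with enveloping algebra $F\#U(\q)$.

We identify the fields tangent to the fibres of $Q\to Q/H$ with the $H$-equivariant rational maps $Q\to\h$, by sending $\sum f_j\otimes x_j$ to the map $g\mapsto\sum f_j(g)\operatorname{Ad}(g)^{-1}x_j$. These fields commute with $F$, and their bracket is the pointwise one. The bracket of any $\xi\in\cA$ with such a map is the derivative of the map along $\xi$. For an $H$-stable subspace $\fa\subset\h$, the maps with values in $\fa$ therefore form an ideal $\tilde\fa$ of $\cA$, of dimension $\dim\fa$ over $F$.

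For $\xi\in\tilde\n$ we have $\chi\circ\xi\in F$. Define
\begin{align*}
U(\tau)&=\big(F\#U(\q)\big)\big/\big(\xi-\chi\circ\xi\mid\xi\in\tilde\n\big),\\
M(\tau)&=Q\times^H\{f\in\q^*\mid f|_\n=\chi\}.
\end{align*}
The elements $\xi-\chi\circ\xi$ form an $F$-space which commutes with $F$ and is stable under $\operatorname{ad}\cA$. So the left ideal which they generate is two-sided, and the PBW Theorem \cite{Ri} gives
\begin{equation}\label{pbw}
\operatorname{gr}U(\tau)=\operatorname{Sym}_F(\cA/\tilde\n).
\end{equation}
Hence $U(\tau)$ is a Noetherian domain. Put $D(\tau)=\Frac U(\tau)$.

We call $\tau$ {\it balanced} if
$$\trdeg_kZ(D(\tau))=\trdeg_kk(M(\tau))^Q.$$
For $\tau=(Q,0,0)$ we have $D(\tau)=D(\q)$ and $M(\tau)=\q^*$. This triple is balanced, because $Z(D(\q))\cong k(\q^*)^Q$ by a theorem of Rentschler and Vergne \cite{RV}.

\begin{lemm}\label{abelian}
Suppose that $\tau$ is not of Heisenberg type. Then there are an algebraically closed field $k'\supset k$ and a triple $\tau'=(H',\n',\chi')$ for $Q_{k'}$, with $\dim\n'>\dim\n$, such that the following statements hold.
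\begin{enumerate}
\item[\rm(i)] $D(\tau')$ is a scalar extension of $D(\tau)$.
\item[\rm(ii)] $M(\tau)$ and $M(\tau')$ have the same generic orbit.
\item[\rm(iii)] If $\tau$ is balanced, then so is $\tau'$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first find an $H$-stable subspace $\fa$ with
$$\n\subsetneq\fa\subset\fu,\qquad[\fa,\fa]\subset\ker\chi.$$
Since $[\h,\n]\subset\ker\chi$, the subspace $\bar\n=\n/\ker\chi$ is central in the nilpotent Lie algebra $\bar\fu=\fu/\ker\chi$. Suppose that no $\fa$ exists. Then every $H$-stable abelian ideal of $\bar\fu$ lies in $\bar\n$. In particular $\bar\n$ is the centre. If $\bar\fu$ had nilpotency class at least $3$, the last but one nonzero term of its lower central series would be abelian and not central. So $[\bar\fu,\bar\fu]\subset\bar\n$, and $\tau$ is of Heisenberg type, contrary to assumption.

Let $P$ be the affine space of linear forms on $\fa$ which extend $\chi$. Let $k_0=k(P)^H$, and let $k'$ be its algebraic closure. Choose a point $\chi'\in P(k')$ of the generic orbit of $H$ on $P$, and let $H'\subset H_{k'}$ be its stabilizer. The unipotent normal subgroup $\exp\fa$ of $H$ acts trivially on $P$, so it lies in $H'_u$. Hence $\tau'=(H',\fa_{k'},\chi')$ is a triple.

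The geometric generic fibre of $Q\times^HP\dashrightarrow P/H$ is $Q_{k'}/H'$. So, with $F_1=k(Q\times^HP)$, we have
$$F':=k'(Q_{k'}/H')=F_1\otimes_{k_0}k'.$$
The inclusion $F\subset F'$ induces a homomorphism $U(\tau)\to U(\tau')$. It sends $\xi\in\tilde\fa$ to the function $[g,\psi]\mapsto\psi(\xi(g))$ on $Q\times^HP$. As $\xi$ runs through a basis of $\tilde\fa$ modulo $\tilde\n$, these functions are affine coordinates on the generic fibre of $Q\times^HP\to Q/H$. Thus the subalgebra $C\subset U(\tau)$ generated by $F$ and $\tilde\fa$ maps isomorphically onto a polynomial ring over $F$ with fraction field $F_1$.

Take an $F$-basis of a complement of $\tilde\fa$ in $\cA$. By \eqref{pbw}, the ordered monomials in it form a left $C$-basis of $U(\tau)$, and their images form a left $F'$-basis of $U(\tau')$. So the homomorphism is injective, and $k_0\subset F_1\subset D(\tau)\subset D(\tau')$. Since $D(\tau')$ is generated by $\q$, $F_1$ and the central field $k'$, we obtain (i).

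Restriction of linear forms to $\fa$ gives a $Q$-invariant dominant rational map $M(\tau)\dashrightarrow P/H$ with geometric generic fibre $M(\tau')$. This proves (ii). Together with (i), it shows that both transcendence degrees in the definition of a balanced triple drop by $\trdeg_kk_0$. This proves (iii).
\end{proof}

\subsection{Triples of Heisenberg type}

Next we assume that $\tau=(H,\n,\chi)$ is of Heisenberg type, with $\dim\fu/\n=2m$. Fix a Levi decomposition $H=R\ltimes H_u$, where $R$ is reductive and possibly disconnected. Let $\fr=\operatorname{Lie}R$, and let $E$ be an $R$-stable complement of $\n$ in $\fu$. The following proposition is the general form of the splitting \eqref{primes}.

\begin{prop}\label{split}
Let $\sigma=(H,\fu,0)$. Then $U(\tau)\cong A_m(k)\otimes U(\sigma)$. Hence $D(\tau)\cong D(\sigma)\langle m\rangle$.
\end{prop}

\begin{proof}
The generic fibre of $Q/R\to Q/H$ is a torsor under a form of $H_u$, so this map has a rational section. The preimage of the section in $Q$ is an $R$-torsor $\Sigma$ over a dense open subset of $Q/H$. Let $\cB\subset\cA$ be the Lie-Rinehart subalgebra of fields tangent to $\Sigma$.

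Restriction to $\Sigma$ identifies $\cA$ with the $R$-invariant rational sections of
$$TQ|_\Sigma=T\Sigma\oplus(\Sigma\times E)\oplus(\Sigma\times\n).$$
Therefore $\cA=\cB\oplus\cE\oplus\tilde\n$, where $\cE\subset\tilde\fu$ consists of the maps which send $\Sigma$ into $E$. Since $\cB$ acts on these maps by differentiation along $\Sigma$, we have $[\cB,\cE]\subset\cE$. Also $\cB\cong\cA/\tilde\fu$, so the enveloping algebra of $\cB$ is $U(\sigma)$.

In $U(\tau)$, the commutator is a nondegenerate $F$-valued alternating form on $\cE$. Choose an $F$-basis $p_1,q_1,\dots,p_m,q_m$ of $\cE$ with $[p_i,q_j]=\delta_{ij}$ and $[p_i,p_j]=[q_i,q_j]=0$. Let $\mathcal S$ be the span of the elements $ee'+e'e$ with $e,e'\in\cE$. Then $\mathcal S$ is closed under commutators, $[\cB,\mathcal S]\subset\mathcal S$, and the adjoint action identifies $\mathcal S$ with $\mathfrak{sp}(\cE)$.

Let $\xi\in\cB$. The commutators of the basis elements are constants. So, by the Jacobi identity, the $F$-linear map given by $p_i\mapsto[\xi,p_i]$ and $q_i\mapsto[\xi,q_i]$ lies in $\mathfrak{sp}(\cE)$. The corresponding element of $\mathcal S$ is
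\begin{equation}\label{sugawara}
\bar\xi=\frac14\sum_i\big([\xi,q_i]p_i+p_i[\xi,q_i]-[\xi,p_i]q_i-q_i[\xi,p_i]\big).
\end{equation}
Set $\xi'=\xi-\bar\xi$. Then $\xi'$ commutes with all $p_i$ and $q_i$. The map $\xi\mapsto\xi'$ is $F$-linear, and $[\xi',f]=\xi(f)$ for $f\in F$. For $\xi,\eta\in\cB$, the difference $[\xi',\eta']-[\xi,\eta]'$ lies in $\mathcal S$ and commutes with all $p_i$ and $q_i$. Hence it is zero.

We obtain a homomorphism $A_m(k)\otimes U(\sigma)\to U(\tau)$. By \eqref{pbw}, $U(\tau)$ is free over $A_m(F)$ on the ordered monomials in a basis of $\cB$. Replacing each $\xi$ by $\xi'$ is unitriangular with respect to the degree in $\cB$. So the homomorphism is bijective.
\end{proof}

Let $T$ be a maximal torus of $R^0$. In the rest of this section $\ft$ denotes its Lie algebra. Let $B\supset T$ be a Borel subgroup of $H^0$, and let $C$ be the centralizer of $T$ in $R$. The group $C$ preserves each root space of $\fr$, so it normalizes $B$. Put
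$$S=CB_u.$$
Since $C\cap R^0=T$, we have $S\cap H^0=S^0=B$ and $S/S^0=C/T$.

\begin{prop}\label{reductive}
Let $K$ be an algebraic closure of $k(\ft^*)$. Then $\overline{D(\tau)}\cong D(\A^m\times(Q/S)_K)$ as $k$-algebras.
\end{prop}

\begin{proof}
Put $H_1=CH^0$, $F_1=k(Q/H_1)$ and $F_2=k(Q/S)$, and consider the triples
$$\sigma_1=(H_1,\fu,0),\qquad\sigma_2=(S,\operatorname{Lie}B_u,0).$$
Let $\mathcal Z$ be the centre of $U(\fr)$.

{\bf Claim 1.} $D(\sigma_1)$ is a scalar extension of $D(\sigma)$.

Every component of $R$ contains an element normalizing $T$ and $B$. By the Harish-Chandra isomorphism, such an element acts trivially on $\mathcal Z$ if and only if it acts on $\ft$ as an element of the Weyl group. As it preserves the positive roots, this means that it lies in $C$. Hence $H_1$ is the kernel of the action of $H$ on $\mathcal Z$, and the finite group $\Pi=H/H_1$ acts faithfully on $\mathcal Z$.

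The extension $F_1/F$ is Galois with group $\Pi$, and $U(\sigma_1)=F_1\otimes_FU(\sigma)$ by \eqref{pbw}. This is a finite free right $U(\sigma)$-module, so $D(\sigma_1)=F_1\otimes_FD(\sigma)$. Thus $\Pi$ acts on $D(\sigma_1)$ with fixed skew field $D(\sigma)$.

The subalgebra of $U(\sigma_1)$ generated by $F_1$ and $\tilde\fr=\tilde\h/\tilde\fu$ is $(k(Q)\otimes U(\fr))^{H_1}$. It contains $\mathcal Z$ as constant maps, compatibly with the action of $\Pi$. These commute with $F_1$ and $\q$, so they are central. Thus $\Pi$ acts faithfully on the central subfield $L=\Frac\mathcal Z$ of $D(\sigma_1)$. By Galois descent, $D(\sigma_1)=D(\sigma)\otimes_{L^\Pi}L$. This proves Claim 1.

{\bf Claim 2.} $D(\sigma_2)\cong D((Q/S)_{k(\ft^*)})$.

The ring $U(\sigma_2)$ is the enveloping algebra of the Lie-Rinehart algebra of invariant rational vector fields on the $C$-torsor $Q/B_u\to Q/S$. The torus $T$ is central in $C$, of finite index $e$. So the transfer $s\mapsto s^e$ is a homomorphism $C\to T$, surjective with finite kernel. Passing to the associated $T$-torsor does not change the invariant vector fields, and a $T$-torsor over $F_2$ is trivial by Hilbert's Theorem 90. Hence the Lie-Rinehart algebra is $\operatorname{Der}_kF_2\oplus(F_2\otimes\ft)$, with $\ft$ central. This proves Claim 2.

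{\bf Claim 3.} $D(\sigma_2)$ is a scalar extension of $D(\sigma_1)$.

The inclusion $F_1\subset F_2$ induces a homomorphism $U(\sigma_1)\to U(\sigma_2)$. By \eqref{pbw}, its associated graded map is the pullback of functions along $M(\sigma_2)\to M(\sigma_1)$. This morphism is surjective, since every element of $\fr^*$ vanishes on the Lie algebra of the unipotent radical of some Borel subgroup of $R^0$. So $D(\sigma_1)\subset D(\sigma_2)$. The inclusion sends $\mathcal Z$ into $k[\ft^*]$ by the Harish-Chandra homomorphism. Thus the central field $k(\ft^*)$ is algebraic over its intersection with $D(\sigma_1)$. It remains to show that $F_2$ lies in the skew field $D'$ generated by $D(\sigma_1)$ and $k(\ft^*)$.

Since $H_1/S=H^0/B$, the generic fibre $\mathcal F$ of $Q/S\to Q/H_1$ is the variety of Borel subalgebras of the reductive $F_1$-Lie algebra $\tilde\fr$. Its function field is $F_2$. Extend scalars to the subfield $L'=F_1(\ft^*)$ of $D'$, and let $\lambda:\ft\to L'$ be the tautological weight. Let $\cD_\lambda$ be the corresponding sheaf of twisted differential operators on $\mathcal F_{L'}$. It is the quotient of $\cO\#U(\tilde\fr)$ in which each section of the bundle of Borel subalgebras is set equal to its value under $\lambda$. These relations hold in $D(\sigma_2)$. So the generic stalk of $\cD_\lambda$, which is a simple ring, embeds in $D(\sigma_2)$.

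The weight $\lambda$ takes no integral value on a coroot. By the theorem of Beilinson and Bernstein \cite{BB}, the enveloping algebra of $\tilde\fr_{L'}$ maps onto the global sections of $\cD_\lambda$, and every nonzero quasi-coherent $\cD_\lambda$-module has a nonzero global section. Both statements descend from the algebraic closure of $L'$ by flat base change.

Let $f\in F_2$. The local sections $\delta$ of $\cD_\lambda$ for which $\delta f$ is regular form a nonzero quasi-coherent left ideal. Take a nonzero global section $\delta$ of this ideal. Then $\delta$ and $\delta f$ are global sections of $\cD_\lambda$, so they lie in $D'$. Hence $f=\delta^{-1}(\delta f)\in D'$. This proves Claim 3.

The proposition follows from the three claims, Proposition \ref{split} and Lemma \ref{scalar}.
\end{proof}

\begin{lemm}\label{orbit}
If $\tau$ is also balanced, then the generic orbit of $M(\tau)$ is stably birational to $(Q/S)_K$, and the generic stabilizer has $S/S^0$ as a quotient.
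\end{lemm}

\begin{proof}
Let $N=\exp\n$, and let $\chi_0\in\fu^*$ be the extension of $\chi$ which vanishes on $E$. For $x\in\fu$, the element $\exp x$ acts on the extensions of $\chi$ to $\fu$ as translation by $-\chi([x,\cdot])$. So $H$ acts transitively on these extensions, and the stabilizer of $\chi_0$ is $RN$. Hence
$$M(\tau)=Q\times^{RN}\{f\in\q^*\mid f|_\fu=\chi_0\}.$$
The map $f\mapsto f|_\fr$ is $R$-equivariant. It is $N$-invariant because $[\n,\h]\subset\ker\chi$. It therefore induces a $Q$-invariant surjection $M(\tau)\to\fr^*/\!/R$.

The generic orbit of $R$ on $\fr^*$ is the orbit of the generic point $\lambda\in\ft^*(K)$, whose stabilizer is $C$. So the geometric generic fibre of our surjection is
$$\Phi=Q_K\times^{CN}X_\lambda,\qquad X_\lambda=\{f\in\q_K^*\mid f|_\fu=\chi_0,\ f|_\fr=\lambda\}.$$
This variety is irreducible, so $k(\fr^*)^R$ is algebraically closed in $k(M(\tau))$. Since $\tau$ is balanced, Proposition \ref{reductive} shows that $k(M(\tau))^Q$ has transcendence degree $\dim\ft$. It follows that $k(M(\tau))^Q=k(\fr^*)^R$, and the generic orbit is dense and open in $\Phi$.

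The generic fibres of
$$\Phi\to(Q/CN)_K,\qquad Q/C\to Q/CN,\qquad Q/C\to Q/S$$
are torsors under unipotent groups, hence affine spaces. This gives the first assertion.

For the second, $CN$ has a dense open orbit in the affine space $X_\lambda$, and the stabilizer of a point of this orbit is the generic stabilizer. The orbit is irreducible, so $(CN)^0$ acts transitively on it. Hence the stabilizer meets every component of $CN$, and it maps onto $CN/TN=C/T=S/S^0$.
\end{proof}

Combining these results, we obtain the structure theorem.

\begin{theo}\label{main2}
Let $Q$ be a connected complex linear algebraic group with Lie algebra $\q$, and let $Z=Z(D(\q))$. There are a field $K$, which is an algebraic closure of both $Z$ and $\C(\q^*)^Q$, an integer $m\ge0$, and a closed subgroup $S\subset Q_K$ with $S^0$ solvable, such that the following statements hold.
\begin{enumerate}
\item[\rm(i)] $D(\q)\otimes_ZK\cong D(\A^m\times Q_K/S)$ as $K$-algebras.
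\item[\rm(ii)] $Q_K/S$ is stably birational to the generic coadjoint orbit.
\item[\rm(iii)] $S/S^0$ is a quotient of the component group of the generic coadjoint stabilizer.
\end{enumerate}
\end{theo}

\begin{proof}
Start with the balanced triple $(Q,0,0)$ and apply Lemma \ref{abelian} as long as possible. Since $\dim\n$ increases at each step, we reach a balanced triple $\tau$ of Heisenberg type over some algebraically closed field $k\supset\C$. By Lemma \ref{scalar}, $\overline{D(\tau)}\cong\overline{D(\q)}$. The generic orbit of $M(\tau)$ is the generic coadjoint orbit. Now apply Proposition \ref{reductive} and Lemma \ref{orbit}.
\end{proof}

\section{Applications and examples}

In this section, we apply Theorem \ref{main2} to prove the conjecture in two general situations, and then return to the Lie algebra $\g$.

\subsection{Lie algebras that satisfy the conjecture}

\begin{theo}\label{main3}
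Let $Q$ be a connected complex linear algebraic group with Lie algebra $\q$.
\begin{enumerate}
\item[\rm(i)] If the generic coadjoint stabilizer is connected, then $\q$ satisfies the weak Gelfand-Kirillov conjecture.
\item[\rm(ii)] If the generic coadjoint orbit is stably rational, then $\q\oplus\mathfrak{aff}^{\,r}$ satisfies the conjecture for all large $r$, where $\mathfrak{aff}$ is the nonabelian Lie algebra of dimension $2$.
\end{enumerate}
\end{theo}

\begin{proof}
(i) By Theorem \ref{main2} (iii), the group $S$ is connected and solvable. So it lies in a Borel subgroup $B'$ of $Q_K$, and $Q_K/S$ is birational to $Q_K/B'\times B'/S$. The first factor is a flag variety. The second is a homogeneous space of a connected solvable group, hence rational \cite{R2}. Therefore $D(\q)\otimes_ZK\cong D_n(K)$ for some $n$.

Choose Weyl generators, and express a basis of $\q$ as fractions in them. There is a finite extension $Z'$ of $Z$ which contains the coefficients of these fractions and is such that the generators lie in $D(\q)\otimes_ZZ'$. Then this skew field is generated by $A_n(Z')$, so it is $D_n(Z')$.

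(ii) Since $D(\mathfrak{aff})=D_1(\C)$, we have $D(\q\oplus\mathfrak{aff}^{\,r})=D(\q)\langle r\rangle$. This skew field has centre $Z$, and over $K$ it becomes $D(\A^{m+r}\times Q_K/S)$. By Theorem \ref{main2} (ii), this variety is rational for large $r$. We conclude as in (i).
\end{proof}

\begin{exam}{\rm
If $Q$ is reductive, the generic coadjoint stabilizer is a maximal torus. If $Q=Q_0\ltimes V_0$, where $V_0$ is a vector group and $Q_0$ acts on $V_0^*$ with trivial generic stabilizer, then it is a subspace of $V_0$. So Theorem \ref{main3} (i) applies to the counterexamples to the original conjecture given in \cite{P} and \cite{AOV1}.}
\end{exam}

\subsection{Lie algebras that do not satisfy the conjecture}

Theorem \ref{main1} allows transcendental extensions of the centre. Hence $\g\oplus\C^s$ is a counterexample for every $s\ge0$, and counterexamples exist in every dimension at least $44$. The failure is also visible on individual complex orbits.

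\begin{coro}
Let $f\in\g^*$ satisfy $\ell_i(f)\Delta_i(f)\ne0$ for $1\le i\le4$. Then the coadjoint orbit of $f$ is isomorphic to $\A^{24}\times Y_\C$, and it is not stably rational.
\end{coro}

\begin{proof}
By the proof of Proposition \ref{split-g}, the open subset of $V^*$ on which no $\ell_i\Delta_i$ vanishes is $\A^4\times M$. The subvarieties $\A^4\times c^{-1}(\gamma)$, $\gamma\in(\C^*)^4$, are irreducible and $G_0$-stable, and $\operatorname{Lie}G_0$ spans their tangent spaces at every point. So they are $G_0$-orbits. Rescaling as in the proof of Theorem \ref{main1} identifies each of them with $\A^4\times Y_\C$, which has dimension $20=\dim G_0$. Thus $f|_V$ has finite stabilizer in $G_0$, and $V$ acts transitively on the linear forms on $\g$ which extend $f|_V$. The orbit of $f$ is therefore $(\operatorname{Lie}G_0)^*\times\A^4\times Y_\C$. Now apply Proposition \ref{irrational}.
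\end{proof}

\begin{rema}{\rm
By \cite{AOV2} and Theorem \ref{main1}, the least dimension of a counterexample lies between $9$ and $44$. We have not determined it. Our construction depends on the torus $\Gm^4$, whose characters link the four conics in \eqref{Y}. We do not know whether there is a counterexample with $[\q,\q]=\q$.}
\end{rema}

\end{document}
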